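# Stability and Morse index of entire solutions of two-dimensional Allen–Cahn systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded entire solutions of $\Delta u=\nabla_uW(u)$ in the plane, with no minimality assumption. Suppose that the metric $2W|du|^2$ has nonpositive curvature. We show that a solution with linear energy growth has a finite number $k$ of ends, and that its Morse index is at least $k-3$, apart from an explicit flat case. This bound is new even for the scalar equation. When $W=\frac12|f|^2$ with $f$ a complex polynomial, we classify all stable solutions, with no assumption on their energy. For the triple-well potential $\frac12|u^3-1|^2$, the nonconstant stable solutions are the heteroclinic connections and a single triple junction.

## 1. Introduction

### 1.1. Formulation of the problem and main results

This paper concerns bounded entire solutions of

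$$\Delta u-\nabla_uW(u)=0,\qquad u:\mathbb R^2\to\mathbb R^m,\quad m\in\{1,2\},\tag{1.1}$$

where $W\ge0$ vanishes on a discrete set of wells. Such solutions are critical points of the energy

$$J(u,\Omega)=\int_\Omega\Big(\frac12|\nabla u|^2+W(u)\Big)\,dz,$$

whose second variation at $u$ is

$$Q(v)=\int_{\mathbb R^2}\big(|\nabla v|^2+D^2W(u)[v,v]\big)\,dz,\qquad v\in C_c^\infty(\mathbb R^2;\mathbb R^m).\tag{1.2}$$

**Definition 1.1.** The *Morse index* $\operatorname{ind}(u)$ is the supremum of the dimensions of the subspaces on which $Q$ is negative definite. A solution is *stable* if $\operatorname{ind}(u)=0$. It is *minimizing* if no smooth compactly supported perturbation lowers $J$. It has *linear energy growth* if $J(u,B_R)\le CR$ for all $R>0$.

A bounded minimizing solution is stable and has linear energy growth. For a stable solution, only the trivial bound $CR^2$ is available a priori.

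We use the following hypotheses, identifying $\mathbb R^2$ with $\mathbb C$.

- $(\mathrm H_1)$ $W\in C^\infty(\mathbb R^m;[0,\infty))$, and $D^2W$ is positive definite at every zero of $W$.
- $(\mathrm H_2)$ Either $m=1$, or $m=2$ and $W\Delta_uW\ge|\nabla_uW|^2$.
- $(\mathrm H_3)$ $m=2$ and $W=\frac12|f|^2$, where $f$ is a nonconstant complex polynomial with simple zeros.

For $m=2$, hypothesis $(\mathrm H_2)$ says that $\log W$ is subharmonic. Equivalently, the degenerate metric $2W|du|^2$, which determines the surface tensions, has nonpositive curvature. Hypothesis $(\mathrm H_3)$ implies the other two and makes this metric flat. It covers the product potentials $\prod_i|u-a_i|^2$ for any number and position of wells. We assume no symmetry, no strict triangle inequality for the surface tensions, and no nondegeneracy of the connections.

The first result bounds the number of interfaces at infinity by the Morse index.

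**Theorem 1.2.** *Assume $(\mathrm H_1)$ and $(\mathrm H_2)$. Let $u$ be a nonconstant bounded solution of (1.1) with linear energy growth.*

*(a) There is a union $\Gamma$ of $k\ge2$ distinct rays from the origin with the following properties. In each component of $\mathbb R^2\setminus\Gamma$, $u$ converges to a well, exponentially in the distance from $\Gamma$. Along each ray, $u$ converges to a nonconstant one-dimensional solution. We say that $u$ has $k$ ends.*

*(b) We have*

$$\operatorname{ind}(u)\ge k-3,$$

*unless $m=2$, $\det\nabla u$ vanishes nowhere, and*

$$|\nabla u|^2+2|\det\nabla u|\equiv2W(u).\tag{1.3}$$

*In this exceptional case $u$ is stable and $\log W$ is harmonic on the open set $u(\mathbb R^2)$.*

*Remark 1.1.* Suppose that $\log W$ is harmonic on no open set, as for $W=(1+|u|^2)\prod_i|u-a_i|^2$. Then a bounded stable solution with linear growth, and in particular a bounded minimizer, has at most three ends, however many wells there are.

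For the scalar equation the growth assumption can be removed.

**Corollary 1.3.** *A nonconstant bounded solution of $\Delta u=u^3-u$ in $\mathbb R^2$ with finite Morse index has linear energy growth and at most $\operatorname{ind}(u)+3$ ends.*

*Remark 1.2.* That finite index implies finitely many ends is a theorem of Wang and Wei [27]. We give an independent proof in a few lines. For solutions with $2n$ ends, the best general bound known to us was $\operatorname{ind}(u)\ge n-1$, due to Mantoulidis [19], whereas Theorem 1.2 gives $2n-3$. For the sine-Gordon potential the index equals $n(n-1)/2$ [18], so our bound is attained for four and six ends.

The second result classifies stable solutions under $(\mathrm H_3)$. Fix a polynomial $P$ with $P'=f$. An *admissible polygon* is a pair $(K,\Psi)$, where $K\subset\mathbb C$ is a compact convex polygon with vertices $p_1,\dots,p_k$, $k\ge3$, and $\Psi:K\to\mathbb C$ is a continuous map such that $P\circ\Psi=\mathrm{id}$ and $f\circ\Psi$ vanishes exactly at the vertices.

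**Theorem 1.4.** *Assume $(\mathrm H_3)$. For a nonconstant bounded solution $u$ of (1.1), the following are equivalent:*

1. *$u$ is stable;*
2. *$u$ is minimizing;*
3. *after an orthogonal change of the variable $z=(x,y)$,*

$$u_x-iu_y=\overline{f(u)}.\tag{1.4}$$

*Every solution with three ends has these properties.*

*The bounded solutions of (1.4) that are not one-dimensional correspond bijectively to the triples $(K,\Psi,\gamma)$, where $(K,\Psi)$ is an admissible polygon and $\gamma\in\mathbb R^k/\mathbb R(1,\dots,1)$. The corresponding solution has $k$ ends and equals $\Psi\circ\nabla\varphi$, where $\varphi$ is convex and*

$$\varphi(z)-\max_j(p_j\cdot z-\gamma_j)\to0\qquad\text{as }\operatorname{dist}(z,\Gamma)\to\infty.$$

**Corollary 1.5.** *Let $W=\frac12|u^3-1|^2$. Up to isometries of the domain, there are exactly four nonconstant bounded stable solutions: one heteroclinic connection for each pair of wells, and one triple junction. The junction is minimizing, is equivariant under the symmetries of the triangle, and is the only solution with three ends.*

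*Remark 1.3.* A translation by $z_0$ changes $\gamma_j$ by $p_j\cdot z_0$, so an admissible $k$-gon carries $k-3$ parameters modulo translations. These deformations are the analogues, in the exceptional case, of the $k-3$ negative directions in Theorem 1.2.

*Remark 1.4.* For $m=2$ we remove the growth assumption only for stable solutions. We do not know whether, under $(\mathrm H_3)$, finite positive index implies linear energy growth.

### 1.2. Earlier work and outline of the paper

Stable solutions of the scalar equation in the plane are one-dimensional [14, 4]. This fact underlies De Giorgi's conjecture in low dimensions, and it has recently been extended to $\mathbb R^3$ [9, 17]. The planar proof uses a positive solution of the linearized equation, and the index bound in [19] counts nodal domains. Neither tool is available for the systems considered here.

The theory of junction solutions has mostly concerned minimizers. Bronsard, Gui and Schatzman [6] constructed an equivariant triple junction. Alikakos and Geng [3] and Sandier and Sternberg [24] constructed minimizing ones without symmetry. Geng proved uniqueness of their blow-downs [11] and classified minimizers in a half-plane by their blow-downs [12]. For general critical points, Bethuel [5] described the sharp-interface limit.

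The closest classification of the solutions themselves is due to Geng [13]. It treats the minimizers of one quartic potential, for which the junction is explicit. That paper asks for wider classes of potentials with such rigidity, and records as open the stability of equivariant junctions under nonsymmetric perturbations. Corollary 1.5 answers the latter question for $\frac12|u^3-1|^2$. Alikakos, Fusco and Geng [2] construct minimizing four-junctions for suitable surface tensions. They leave open the marginal case in which the tensions are the distances between the vertices of a regular polygon. Theorem 1.4 covers this case for $f=u^N-1$; see Remark 6.1.

One-dimensional solutions for $W=\frac12|f|^2$ were studied in [1]. Equation (1.4) is the Bogomolny equation for wall junctions in the Wess–Zumino model [15, 8], and its relation to convex polygons of critical values is central to [10]. Periodic networks of such junctions were considered in [23]. By Theorem 1.4, they are all unstable.

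Our arguments use a gradient bound of Modica type, proved by the method of [21, 7]. Such bounds fail for general systems [25]; see [16] for a monotonicity formula for a particular potential. We also use the potential of the stress-energy tensor. Smyrnelis [25] observed that Modica's estimate makes this potential convex. For the scalar equation, a structure theorem like Theorem 1.2(a) is due to Wang [26]. The implication from stability to (1.4) is modelled on Micallef's theorem [20] that stable parabolic minimal surfaces in $\mathbb R^4$ are holomorphic.

Section 2 proves the gradient bound and attaches a convex set $K$ to each solution. Section 3 shows that $K$ is a polygon when the energy grows linearly, with one edge for each end. In Section 4 we write the second variation along deformations of the domain as a difference of two squares. A scalar elliptic equation then produces $k-3$ deformations that annihilate the positive square. Section 5 treats stable solutions by means of two further test fields. Section 6 solves (1.4).

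## 2. Preliminaries

### 2.1. Notation

- We write $\partial=\partial_x-i\partial_y$ and $\bar\partial=\partial_x+i\partial_y$. Thus $\Delta=\partial\bar\partial$ and $2|\nabla v|^2=|\partial v|^2+|\bar\partial v|^2$. A dot denotes the real scalar product.
- Along a solution, $W$ stands for $W(u)$. We set $G=\nabla_uW(u)$, $\alpha=\bar\partial u$ and $\beta=\partial u$, so that (1.1) reads $\partial\alpha=\bar\partial\beta=G$.
- We set $\psi=W-\frac12|\nabla u|^2$, $\kappa=\det\nabla u$ (with $\kappa=0$ if $m=1$), and $\Lambda=\psi^2-\kappa^2$. Then
$$|\alpha|^2-2W=-2(\psi+\kappa),\qquad|\beta|^2-2W=-2(\psi-\kappa).\tag{2.1}$$
- For a $2\times2$ matrix $N$, let $|N|_\pm^2=|N|^2\pm2\det N$. Both $|\cdot|_+$ and $|\cdot|_-$ are seminorms, and $|a\otimes b|_\pm=|a||b|$. The first vanishes exactly on symmetric traceless matrices.
- We put $\eta_R(z)=\zeta(\log|z|/\log R)$, where $\zeta$ is a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then
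$$\int\big(|\nabla\eta_R|^2+|\Delta\eta_R|\big)\,dz\le C/\log R.\tag{2.2}$$
- Positive constants $c,C$ may depend on $W$ and $u$.

All derivatives of a bounded solution are bounded. Hence any sequence of its translates has a subsequence converging smoothly on compact sets to a solution.

### 2.2. A gradient estimate

**Proposition 2.1.** *Assume $(\mathrm H_1)$ and $(\mathrm H_2)$, and let $u$ be a nonconstant bounded solution. Then*

$$\psi\ge|\kappa|,\tag{2.3}$$

$$W(u)>0,\qquad|\nabla\log W(u)|\le\sqrt2\,|G|/\sqrt W\le C.\tag{2.4}$$

*Each of the functions $\psi+\kappa$ and $\psi-\kappa$ is either everywhere positive or identically zero.*

*Proof.* Put $A=|\alpha|^2-2W$ and $A'=|\beta|^2-2W$. A reflection of the domain exchanges them.

*Step 1: an identity.* Since $\bar\partial(2W)=\bar G\alpha+G\bar\beta$, we have

$$\bar\partial A=\bar\alpha\,\bar\partial\alpha-G\bar\beta,\qquad\Delta A=|\bar\partial\alpha|^2-|G|^2+\bar\alpha\,\bar\partial G-\bar\beta\,\partial G.$$

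If $m=2$, the Hessian of $W$ acts as $v\mapsto\frac12(\Delta_uW)v+\nu\bar v$ for some $\nu\in\mathbb C$. The terms containing $\nu$ cancel, and

$$\bar\alpha\,\bar\partial G-\bar\beta\,\partial G=\tfrac12\Delta_uW\,(|\alpha|^2-|\beta|^2).$$

If $m=1$, both sides of this equality vanish. Eliminating $\bar\partial\alpha$, we obtain

$$|\alpha|^2\Delta A=|\nabla A|^2+2\operatorname{Re}(G\bar\beta\,\partial A)+(A-A')\big(\tfrac12A\,\Delta_uW+N_0\big),\tag{2.5}$$

where $N_0=W\Delta_uW-|\nabla_uW|^2$.

*Step 2: propagation of maxima.* Suppose that $M\ge0$, and that $A,A'\le M$ and $2W+M>0$ everywhere. We claim that if $A=M$ at one point, then $A\equiv M$.

Let $Y=M-A\ge0$. Near a zero of $Y$, $|\alpha|$ is bounded below. If $m=1$, the last term of (2.5) vanishes. If $m=2$, then $N_0\ge0$ and $\Delta_uW\ge0$ by $(\mathrm H_2)$. Since $A-A'\ge-Y$, that term equals

$$(A-A')\big(\tfrac12M\Delta_uW+N_0\big)-\tfrac12(A-A')Y\Delta_uW\ge-CY.$$

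In both cases $\Delta Y\le C(|\nabla Y|+Y)$ near the zero. By the strong maximum principle the zero set of $Y$ is open, which proves the claim.

*Step 3: proof of (2.3).* For $m=1$, (2.3) is Modica's inequality $\frac12|\nabla u|^2\le W(u)$ [21]. Let $m=2$ and suppose that $M=\sup\max(A,A')>0$. After passing to a limit of translates, and reflecting if necessary, Step 2 gives $A'\le A\equiv M$. Thus $\kappa\le0$, and

$$\int_{B_R}|\kappa|\,dz=\Big|\int_{\partial B_R}u^1\,du^2\Big|\le CR.$$

Hence there are disks of radii tending to infinity on which the integral of $|\kappa|$ tends to zero. A second limit of translates gives a bounded solution with

$$\kappa\equiv0,\qquad|\nabla u|=\rho(u),\qquad\text{where }\rho=\sqrt{2W+M}.$$

Its gradient has rank one everywhere. Locally $u=\sigma(t(z))$, where $\sigma$ is a unit speed curve and $|\nabla t|=\rho(u)$. The component of (1.1) normal to $\sigma$ reads $\sigma''=(\nabla\log\rho)^\perp$. This is the geodesic equation of the metric $\rho^2|du|^2$.

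Choose a unit vector field on $\mathbb R^2$ orthogonal to $\ker\nabla u$. Along a complete integral curve of this field, $u$ traces a bounded geodesic of infinite length. But $\rho^2|du|^2$ is complete, and its curvature is nonpositive because

$$\rho^2\Delta_u\rho^2-|\nabla_u\rho^2|^2=4N_0+2M\Delta_uW\ge0.$$

By the Cartan–Hadamard theorem its geodesics minimize length globally, a contradiction.

*Step 4.* On bounded sets $|\nabla_uW|^2\le CW$. By (2.3), $|\nabla(W(u))|\le|G|\sqrt{2W}\le CW$. If $W(u)$ vanished at a point, it would vanish identically and $u$ would be constant. This proves (2.4). The last assertion is Step 2 with $M=0$. ∎

In particular, either $\Lambda>0$ everywhere or $\Lambda\equiv0$.

### 2.3. The stress potential

Set $\Phi=\nabla u^T\nabla u+\psi I$. Its cofactor matrix is $(\frac12|\nabla u|^2+W)I-\nabla u^T\nabla u$, which is divergence free by (1.1). Hence $\Phi=D^2\varphi$ for a smooth function $\varphi$, and $\varphi$ is convex by (2.3). A direct computation and the Cayley–Hamilton theorem give

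$$\Delta\varphi=2W,\qquad\det\Phi=2W\psi-\Lambda,\qquad\Phi^2=2W\,\nabla u^T\nabla u+\Lambda I.\tag{2.6}$$

Let $K$ be the closure of $\nabla\varphi(\mathbb R^2)$, and let $h(z)=\sup_{p\in K}p\cdot z$. The set $K$ is convex, and its interior lies in $\nabla\varphi(\mathbb R^2)$ [22, §23].

**Lemma 2.2.** *Let $u$ be as in Proposition 2.1.*

*(i) $u$ has linear energy growth if and only if $K$ is bounded.*

*(ii) Either $\psi\equiv0$ and $u$ is one-dimensional, or $\Phi>0$ everywhere.*

*(iii) If $\Phi>0$, then $\nabla\varphi$ is a diffeomorphism onto $\operatorname{int}K$. Moreover $u=\Psi\circ\nabla\varphi$, where $\Psi$ is uniformly continuous on $K$ and*

$$\sqrt{2W(\Psi)}\;\|D\Psi\|\le1\quad\text{in }\operatorname{int}K.\tag{2.7}$$

*Proof.* (i) The energy density lies between $W$ and $2W$. By convexity, $\partial_r\varphi(re)$ increases to $h(e)$ for each $e\in S^1$. Therefore

$$\frac1R\int_{B_R}2W\,dz=\int_{S^1}\partial_r\varphi(Re)\,de\ \nearrow\ \int_{S^1}h\,de.$$

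The limit is finite if $K$ is bounded. Otherwise $K$ contains a ray, and $h=+\infty$ on a half-circle.

(ii) If $\Phi$ is singular at a point, then $\psi=\kappa=0$ there, and hence everywhere by Proposition 2.1. Then $\det\Phi\equiv0$, so $K$ has empty interior and lies in a line. For $e$ normal to that line, $|\partial_eu|^2=\varphi_{ee}=0$.

(iii) The map $\nabla\varphi$ is injective and open. Put $\Psi=u\circ(\nabla\varphi)^{-1}$, so that $D\Psi=\nabla u\,\Phi^{-1}$. Then (2.7) follows from (2.6) and $\Lambda\ge0$. Thus $\Psi$ maps a segment of length $\ell$ to a path with $\int\sqrt{2W}\,|d\Psi|\le\ell$. This path stays in a fixed compact set containing finitely many wells, so its endpoints are close when $\ell$ is small. Hence $\Psi$ is uniformly continuous and extends to $K$. ∎

## 3. Asymptotic behavior at infinity

In this section we assume $(\mathrm H_1)$ and $(\mathrm H_2)$, and $u$ is a nonconstant bounded solution with linear energy growth.

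At a well $a$ we have $D^2W(a)=\mu^2I$ for some $\mu>0$. Indeed, if $m=2$ and the eigenvalues are $\lambda_1,\lambda_2$, then $(\mathrm H_2)$ along the first eigendirection gives $\frac12\lambda_1(\lambda_1+\lambda_2)\ge\lambda_1^2$, and symmetrically along the second.

By (1.1) and (2.4), there is therefore $\delta>0$ such that, for each well $a$ in the closure of the range,

$$\Delta|u-a|\ge\big(\tfrac9{10}\mu\big)^2|u-a|,\qquad|\nabla\log W(u)|\le3\mu\qquad\text{where }|u-a|<\delta.\tag{3.1}$$

Comparison with the radial solution of $\Delta v=(\frac9{10}\mu)^2v$ shows that

$$|u-a|<\delta\ \text{ in }B_R(z)\quad\Longrightarrow\quad|u(z)-a|\le Ce^{-3\mu R/4}.\tag{3.2}$$

**Proposition 3.1.** *Suppose $\Phi>0$. Then $K$ is a polygon. Let $p_1,\dots,p_k$ be its vertices in cyclic order, and set*

$$S_j=\{z:p_j\cdot z=h(z)\},\qquad\Gamma=\bigcup_j\partial S_j,\qquad d(z)=\operatorname{dist}(z,\Gamma).$$

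*Each $a_j=\Psi(p_j)$ is a well, and there are constants $\gamma_j$ such that in $S_j$,*

$$|u-a_j|+|\nabla\varphi-p_j|+|\varphi-p_j\cdot z+\gamma_j|\le Ce^{-cd},\tag{3.3}$$

$$|\nabla\varphi-p_j|^2\le CW(u).\tag{3.4}$$

*Let $e$ be the outer unit normal and $\tau$ the unit direction of the edge from $p_j$ to $p_{j+1}$. Then $u(z+te)\to U_j(z\cdot\tau)$ smoothly on compact sets as $t\to\infty$. The solution $U_j$ joins $a_j$ to $a_{j+1}$, its range is the image of the open edge under $\Psi$, and*

$$\tfrac12|U_j'|^2=W(U_j)>0,\qquad\int_{\mathbb R}2W(U_j)\,ds=|p_{j+1}-p_j|.\tag{3.5}$$

*Proof.* For $e\in S^1$, let $K_e=\{p\in K:p\cdot e=h(e)\}$. If $|z_n|\to\infty$ and $z_n/|z_n|\to e$, then every limit point of $\nabla\varphi(z_n)$ lies in $K_e$. To see this, divide the inequality $(\nabla\varphi(z_n)-\nabla\varphi(z))\cdot(z_n-z)\ge0$ by $|z_n|$.

*Step 1: $\Psi$ sends extreme points to wells.* Suppose $K_e=\{p\}$. Then

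$$\int_{B_1(te)}2W\,dz=\int_{\partial B_1(te)}(\nabla\varphi-p)\cdot\nu\,d\mathcal H^1\to0\qquad\text{as }t\to\infty.$$

Since $u\to\Psi(p)$ on these disks, $\Psi(p)$ is a well. Every extreme point is a limit of exposed points [22, Theorem 18.6], and $\Psi$ is continuous.

*Step 2: $K$ is a polygon.* Choose $\ell_0>0$ such that $|\Psi(p)-\Psi(p')|<\delta$ whenever $|p-p'|\le\ell_0$. Only finitely many faces $K_e$ have length at least $\ell_0$.

Let $e$ be any other direction. The face $K_e$ contains an extreme point, so $\Psi(K_e)\subset B_\delta(a)$ for some well $a$. Thus $|u-a|<\delta$ far out in a cone around $e$. By (3.2), $W$ decays exponentially in a smaller cone, and so does $\Phi$, since $0\le\Phi\le2WI$. Consequently $\nabla\varphi$ converges exponentially in that cone to a single point, which belongs to $K_{e'}$ for all $e'$ near $e$.

So $h$ is locally linear away from finitely many rays, and $K$ is a polygon.

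Now take $e$ in the interior of $S_j$. Since $\nabla\varphi(te)\to p_j$ exponentially, the tangent planes of $\varphi$ at $te$ converge to an affine function $p_j\cdot z-\gamma_j\le\varphi$. We also have $\varphi\le\varphi(0)+h$. Hence

$$|\varphi-h|\le C.\tag{3.6}$$

*Step 3: the ends.* Let $e$ and $\tau$ be as in the statement. The function $\varphi(z+te)-th(e)$ is nonincreasing in $t$. By (3.6), it converges to a function $\varphi_\infty$ at bounded distance from $\max(p_j\cdot z,p_{j+1}\cdot z)$. The convergence is smooth, and necessarily

$$\varphi_\infty(z)=h(e)\,z\cdot e+\chi(z\cdot\tau)$$

with $\chi$ convex. Thus $\nabla\varphi_\infty$ runs along the edge from $p_j$ to $p_{j+1}$, and $u(z+te)$ converges to $U_j(z\cdot\tau):=\Psi(\nabla\varphi_\infty(z))$.

In the limit $\varphi_{ee}=|\partial_eu|^2+\psi$ vanishes. Hence $\frac12|U_j'|^2=W(U_j)$ and $\chi''=2W(U_j)$. As $\chi$ is not affine, (2.4) gives $W(U_j)>0$ everywhere. This proves the assertions about $U_j$. It also shows that $W(u)\ge c$ on $\Gamma$.

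*Step 4: estimates in the sectors.* By (3.6), $\varphi-p_j\cdot z$ is convex and bounded in $S_j$, so $|\nabla\varphi-p_j|\le C/d$ there. Hence $|u-a_j|<\delta$ on $S_j\cap\{d>R_0\}$ for some $R_0$. With $\mu$ the constant of the well $a_j$, we obtain

$$c\,e^{-3\mu d}\le W(u)\le Ce^{-3\mu d/2}\qquad\text{in }S_j.\tag{3.7}$$

The upper bound follows from (3.2). For the lower bound, integrate (2.4) and (3.1) along the segment from the nearest point of $\Gamma$.

For $e$ in the interior of $S_j$ and $z\in S_j$, we have $d(z+te)\ge d(z)+ct$. Integrating $\Phi$ along this ray gives $|\nabla\varphi-p_j|\le Ce^{-3\mu d/2}$. Together with (3.7), this yields (3.4). A second integration completes the proof of (3.3). ∎

*Proof of Theorem 1.2(a).* If $\Phi>0$, apply Proposition 3.1. Otherwise $u=U(z\cdot\tau)$ by Lemma 2.2, and linear growth gives $\int W(U)<\infty$. By (2.4) and (3.2), $U$ converges exponentially to wells at $\pm\infty$. The statement then holds with $k=2$. ∎

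## 4. Lower bound for the Morse index

We keep $(\mathrm H_1)$ and $(\mathrm H_2)$. For a vector field $X$, write $\nabla u\,X=\sum_iX^i\partial_iu$ and $(\nabla X)_{il}=\partial_lX^i$.

**Lemma 4.1.** *Let $u$ be a nonconstant bounded solution. For every $X\in C_c^\infty(\mathbb R^2;\mathbb R^2)$,*

$$Q(\nabla u\,X)=\int\frac{|\Phi\nabla X|_+^2-\Lambda\,|\nabla X|_-^2}{2W}\,dz.\tag{4.1}$$

*Proof.* The derivatives $u_x,u_y$ solve the linearized equation. Expanding $Q$ and integrating by parts therefore gives

$$Q(\nabla u\,X)=\int\Big(|\nabla u\,\nabla X|^2+(X^1\nabla X^2-X^2\nabla X^1)\cdot\xi\Big)\,dz,$$

where $\xi_l=\partial_lu_x\cdot u_y-\partial_lu_y\cdot u_x$. By (1.1), $\xi=(\psi_y,-\psi_x)$. A second integration by parts yields

$$Q(\nabla u\,X)=\int\big(|\nabla u\,\nabla X|^2+2\psi\det\nabla X\big)\,dz.$$

For any matrix $N$, (2.6) gives

$$2W|\nabla u\,N|^2=|\Phi N|^2-\Lambda|N|^2,\qquad4W\psi\det N=2\det(\Phi N)+2\Lambda\det N.$$

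Adding these identities proves (4.1). ∎

Suppose now that $\Phi>0$. To find fields that annihilate the first term of (4.1), consider the scalar operator

$$\mathcal Lw=\Delta w-B\cdot\nabla w,\qquad B=\Phi^{-1}\nabla\Delta\varphi=2(D\Psi)^TG.$$

The drift $B$ is smooth, and it is bounded by (2.4) and (2.7). Every affine function of $\nabla\varphi$ solves $\mathcal Lw=0$.

If $\mathcal Lw=0$ and $X=\Phi^{-1}\nabla w$, then

$$\Phi\nabla X=D^2w-\sum_iX^i\partial_i\Phi.$$

This matrix is symmetric, and its trace is $\mathcal Lw=0$. Thus

$$|\Phi\nabla X|_+=0.\tag{4.2}$$

The next lemma provides solutions with an arbitrarily prescribed limit in each phase.

**Lemma 4.2.** *In the setting of Proposition 3.1, for each $j$ there is an entire solution $w_j$ of $\mathcal Lw_j=0$ such that $w_j\to\delta_{ij}$ as $d\to\infty$ in $S_i$, and*

$$|\nabla w_j|^2\le CW(u).\tag{4.3}$$

*Proof.* For each vertex $p_i$, choose an affine function $\ell_i$ with $\ell_i(p_i)=0$ and $\ell_i\ge1$ at the other vertices. Triangulate $K$ using only its vertices, and let $H$ be the piecewise affine function with $H(p_i)=\delta_{ij}$. Then $|H-\delta_{ij}|\le\ell_i$ on $K$ for every $i$.

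Solve $\mathcal Lw=0$ in $B_R$ with boundary values $H(\nabla\varphi)$. Since $\mathcal L(\ell_i(\nabla\varphi))=0$, the maximum principle gives

$$|w-\delta_{ij}|\le\ell_i(\nabla\varphi)\qquad\text{for all }i.$$

A subsequential limit as $R\to\infty$ is an entire solution $w_j$ with the same bounds. It has the required limits by (3.3).

For $z\in S_i$, the interior gradient estimate for $\mathcal L$ gives

$$|\nabla w_j(z)|\le C\sup_{B_1(z)}|\nabla\varphi-p_i|\le C|\nabla\varphi(z)-p_i|+C\sup_{B_1(z)}W.$$

By (3.4) and (2.4), the right side is at most $C\sqrt{W(u(z))}$. ∎

*Proof of Theorem 1.2(b).* If $u$ is one-dimensional, then $k=2$ and there is nothing to prove. So let $\Phi>0$.

Suppose first that $\Lambda\equiv0$. Then $|\kappa|=\psi>0$, which is the exceptional case. Every test field has the form $\nabla u\,X$, so $u$ is stable by (4.1). After a reflection, $A\equiv0$ and $A'<0$ in (2.5). Hence $N_0(u)\equiv0$, which means that $\log W$ is harmonic on $u(\mathbb R^2)$.

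Otherwise $\Lambda>0$ everywhere. Let $E=\operatorname{span}\{w_4,\dots,w_k\}$, a space of dimension $k-3$, and fix a norm on it. For $w\in E$, put $X=\Phi^{-1}\nabla w$. By (4.2),

$$|\Phi\nabla(\eta_RX)|_+=|\nabla w|\,|\nabla\eta_R|.$$

We also have

$$|\nabla(\eta_RX)|_-^2\ge\tfrac12\eta_R^2|\nabla X|_-^2-|X|^2|\nabla\eta_R|^2,$$

and (2.6) gives $\Lambda|X|^2\le|\Phi X|^2=|\nabla w|^2$. Using (4.1), (4.3) and (2.2), we obtain

$$\begin{aligned}Q(\eta_R\nabla u\,X)&\le-\int_{B_R}\frac{\Lambda}{4W}|\nabla X|_-^2\,dz+\int\frac{|\nabla w|^2}{W}|\nabla\eta_R|^2\,dz\\&\le-\int_{B_R}\frac{\Lambda}{4W}|\nabla X|_-^2\,dz+\frac{C\|w\|^2}{\log R}.\end{aligned}\tag{4.4}$$

Suppose that $|\nabla X|_-\equiv0$, that is, $|\nabla X|^2=2\det\nabla X$. By (4.2), $\det\nabla X\le0$. Hence $X$ is constant, and $w$ is an affine function of $\nabla\varphi$. This affine function vanishes at $p_1,p_2,p_3$, which are not collinear. So $w=0$.

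Since $E$ has finite dimension, the last integral in (4.4) is therefore at least $c\|w\|^2$ for all large $R$, with $c$ independent of $R$. For $R$ large enough, $Q(\eta_R\nabla u\,X)<0$ for every nonzero $w\in E$. This proves $\operatorname{ind}(u)\ge k-3$. ∎

*Proof of Corollary 1.3.* Here $W=\frac14v^2$, where $v=1-u^2\in(0,1]$. If $\psi\equiv0$, then $u$ is the one-dimensional heteroclinic. By Lemma 2.2, we may therefore assume that $\Phi>0$.

A direct computation gives $-\Delta v+W''(u)v=-4\psi$. Hence

$$Q(\eta v)=\int\big(v^2|\nabla\eta|^2-4\psi v\,\eta^2\big)\,dz.$$

A solution of finite index is stable outside some disk. Take $\eta=\eta_0\eta_R$, where $\eta_0$ vanishes on that disk and equals $1$ outside a larger one. Letting $R\to\infty$ gives $\int\psi v<\infty$. By (2.6),

$$|K|=\int\det\Phi\,dz\le\int2W\psi\,dz\le\int\psi v\,dz<\infty.$$

A convex set with nonempty interior and finite area is bounded. By Lemma 2.2, $u$ has linear energy growth, and Theorem 1.2 applies. ∎

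## 5. Classification of stable solutions

From now on we assume $(\mathrm H_3)$. Let $u$ be a nonconstant bounded solution, with no condition on its energy. We have

$$G=f(u)\overline{f'(u)},\qquad D^2W(u)[v,v]=|f'(u)|^2|v|^2+\operatorname{Re}\big(\overline{f(u)}f''(u)v^2\big).$$

By Proposition 2.1, $b=\overline{f(u)}$ vanishes nowhere, and the functions

$$q=\alpha/b,\qquad r=\beta/b$$

satisfy $|q|,|r|\le1$. Moreover $4\Lambda=|b|^4(1-|q|^2)(1-|r|^2)$. The chain rule and (1.1) give

$$\partial b=G\bar q,\qquad\bar\partial b=G\bar r,\qquad\partial q=\frac Gb(1-|q|^2),\qquad\bar\partial r=\frac Gb(1-|r|^2).\tag{5.1}$$

**Lemma 5.1.** *If $\Lambda\equiv0$, then $u$ satisfies (1.4) after an orthogonal change of variable. Every smooth solution of (1.4) is a minimizing solution of (1.1).*

*Proof.* After a reflection, $|r|\equiv1$. By (5.1), $r$ is holomorphic, hence constant. A rotation of the domain makes $r=1$, which is (1.4).

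For the second assertion we use the Bogomolny identity [15, 8], valid for every smooth map $v$:

$$\tfrac12|\nabla v|^2+W(v)=\tfrac12\big|\partial v-\overline{f(v)}\big|^2+\operatorname{div}P(v)-\det\nabla v.$$

The integrals of the last two terms do not change under compactly supported perturbations. ∎

The deformations of Section 4 were built from the ends of $u$, which are no longer available. Instead we use the fields

$$v_1=b+s,\qquad v_2=i(b-s),\qquad\text{where }s=\frac{\alpha\beta}{b}=bqr.$$

They are smooth and bounded. For a solution of (1.4), they equal $2u_x$ and $2u_y$. Write $\mathsf q(v)=|\nabla v|^2+D^2W(u)[v,v]$.

**Lemma 5.2.** *We have $\mathsf q(v_1)+\mathsf q(v_2)=2\Delta|\nabla u|^2-\mathcal E$, where*

$$\mathcal E=|b|^2\Big((1-|r|^2)\,|\bar\partial q|^2+(1-|q|^2)\,|\partial r|^2\Big)\ge0.$$

*Proof.* For any complex functions $g_1,g_2$, the sum $\mathsf q(g_1+g_2)+\mathsf q(i(g_1-g_2))$ equals

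$$2\big(|\nabla g_1|^2+|\nabla g_2|^2\big)+2|f'|^2\big(|g_1|^2+|g_2|^2\big)+4\operatorname{Re}(\bar ff''g_1g_2).$$

For $(g_1,g_2)=(\beta,\alpha)$, this sum is $4\mathsf q(u_x)+4\mathsf q(u_y)=2\Delta|\nabla u|^2$. Subtract it from the sum for $(b,s)$. Since $bs=\alpha\beta$, the terms containing $f''$ cancel. Using $\partial\alpha=\bar\partial\beta=G$ and (5.1), we are left with

$$\big(|\bar\partial s|^2-|\bar\partial\alpha|^2\big)+\big(|\partial s|^2-|\partial\beta|^2\big)+|G|^2\Big(|q|^2+|r|^2-2+2(1-|q|^2)(1-|r|^2)\Big).\tag{5.2}$$

From $s=q\beta$ and $\alpha=qb$ we get

$$\bar\partial s=r\,b\,\bar\partial q+qG,\qquad\bar\partial\alpha=b\,\bar\partial q+\bar r\,qG.$$

The cross terms in the two squared moduli agree, so

$$|\bar\partial s|^2-|\bar\partial\alpha|^2=(1-|r|^2)\big(|q|^2|G|^2-|b\,\bar\partial q|^2\big).$$

In the same way,

$$|\partial s|^2-|\partial\beta|^2=(1-|q|^2)\big(|r|^2|G|^2-|b\,\partial r|^2\big).$$

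After substitution in (5.2), the coefficient of $|G|^2$ vanishes and the remainder is $-\mathcal E$. ∎

**Proposition 5.3.** *If $u$ is stable, or if $u$ has three ends, then $\Lambda\equiv0$.*

*Proof.* Let $u$ be stable. For a cutoff $\eta$,

$$Q(\eta v)=\int\big(\eta^2\mathsf q(v)-|v|^2\eta\Delta\eta\big)\,dz.$$

Apply this to $v_1$ and $v_2$. Stability, Lemma 5.2 and (2.2) give

$$\int\eta_R^2\,\mathcal E\,dz\le\int\Big(2|\nabla u|^2\Delta(\eta_R^2)-(|v_1|^2+|v_2|^2)\,\eta_R\Delta\eta_R\Big)\,dz\le\frac C{\log R}.$$

Thus $\mathcal E\equiv0$. Suppose $\Lambda>0$, so that $|q|,|r|<1$. Then $\bar\partial q=0$, and $q$ is constant by Liouville's theorem. By (5.1), $G\equiv0$. So $u$ is bounded and harmonic, hence constant, a contradiction.

Now let $u$ have three ends, so that $K$ is a triangle. Each $U_j$, viewed as a solution on $\mathbb R^2$, has $\Lambda\equiv0$. By Lemma 5.1, $(P\circ U_j)'=2W(U_j)\,\tau_j$ for a constant unit vector $\tau_j$. By (3.5),

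$$|P(a_{j+1})-P(a_j)|=|p_{j+1}-p_j|.$$

By (2.7), the map $P\circ\Psi:K\to\mathbb C$ is $1$-Lipschitz. After composition with an isometry, it fixes the three vertices. Let $p'$ be the image of a convex combination $p=\sum\lambda_ip_i$. Then

$$|p'-p|^2=\sum_i\lambda_i\big(|p'-p_i|^2-|p-p_i|^2\big)\le0.$$

So $P\circ\Psi$ is an isometry. This means that $\Phi^2=2W\,\nabla u^T\nabla u$, and (2.6) gives $\Lambda\equiv0$. ∎

## 6. Existence and uniqueness of junctions

Let $u$ be a nonconstant bounded solution of (1.4). Then

$$\partial(P(u))=2W,\qquad\bar\partial(P(u))=\alpha\bar\beta.$$

By the definition of $\Phi$, the function $\nabla\varphi=\varphi_x+i\varphi_y$ has the same derivatives. We normalize $\varphi$ so that $\nabla\varphi=P(u)$. In particular $K$ is bounded, and $u$ has linear energy growth.

Suppose that $u$ is not one-dimensional. Then $P\circ\Psi=\mathrm{id}$, and $(K,\Psi)$ is admissible by Proposition 3.1 and (2.4). The constants $\gamma_j$ in (3.3) are determined up to a common additive constant. Finally,

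$$\Delta\varphi=g(\nabla\varphi),\qquad g=|f\circ\Psi|^2.\tag{6.1}$$

For any admissible polygon, $\Psi$ is holomorphic in $\operatorname{int}K$, and $|\nabla g|=2|f'(\Psi)|$ there. So $g$ is Lipschitz on $K$. Since the zeros of $f$ are simple, we also have

$$g(p)\ge c\min_j|p-p_j|\qquad\text{on }K.\tag{6.2}$$

**Proposition 6.1.** *Every triple $(K,\Psi,\gamma)$ as in Theorem 1.4 arises from exactly one bounded solution of (1.4).*

*Proof. Uniqueness.* Let $w$ be the difference of two potentials with the same data. By (6.1) and (3.3),

$$|\Delta w|\le C|\nabla w|,\qquad|w|\le Ce^{-cd}.$$

Suppose $\sup w>0$, and translate along a maximizing sequence $z_n$. A limit of the translates attains its maximum, so it is a positive constant by the strong maximum principle. But for every $L$ there are points within distance $CL$ of $z_n$ at which $d\ge L$. For large $L$ this contradicts the decay of $w$. Hence $w\le0$, and $w=0$ by symmetry.

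*Existence.* Extend $g$ to a bounded Lipschitz function on $\mathbb R^2$. Set

$$\varphi_0=\max_j(p_j\cdot z-\gamma_j),\qquad\varphi_1=\frac1\varepsilon\log\sum_je^{\varepsilon(p_j\cdot z-\gamma_j)}.$$

Each affine function in the maximum solves (6.1). The difference $\varphi_1-\varphi_0$ is nonnegative and bounded, and tends to zero as $d\to\infty$.

The gradient of $\varphi_1$ is a convex combination $\sum\lambda_ip_i$, with weights proportional to the exponentials. Let $\ell_j$ be as in Lemma 4.2. For every $j$,

$$\Delta\varphi_1=\varepsilon\sum_i\lambda_i|p_i-\nabla\varphi_1|^2\le\varepsilon\sum_i\lambda_i|p_i-p_j|^2\le C\varepsilon\,\ell_j(\nabla\varphi_1)\le C\varepsilon|\nabla\varphi_1-p_j|.$$

By (6.2), $\varphi_1$ is a supersolution of (6.1) when $\varepsilon$ is small.

Since $g$ is bounded, Schauder's fixed point theorem gives a solution of (6.1) in $B_R$ with boundary values $\varphi_1$. By comparison, it lies between $\varphi_0$ and $\varphi_1$. Letting $R\to\infty$ gives an entire solution $\varphi$ with the same bounds. In particular,

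$$\varphi(z+z')-\varphi(z)\le h(z')+C\qquad\text{for all }z,z',\tag{6.3}$$

and $\nabla\varphi$ is bounded by interior estimates.

We claim that $\nabla\varphi$ takes values in $\operatorname{int}K$. For $e\in S^1$, the function $\varphi_e$ belongs to $W^{2,p}_{\rm loc}$ for all finite $p$, and $|\Delta\varphi_e|\le C|\nabla\varphi_e|$. In a suitable limit of translates, $\varphi_e$ attains its supremum and is therefore constant. Then (6.3) gives $\sup\varphi_e\le h(e)$. If $\varphi_e=h(e)$ at some point, the same holds everywhere. This is impossible, since $\varphi-h$ is bounded and $h(e)+h(-e)>0$. The claim follows.

Set $u=\Psi(\nabla\varphi)$. Then

$$f(u)\,\partial u=\partial(P(u))=\Delta\varphi=|f(u)|^2>0,$$

so $u$ solves (1.4). The bounds $\varphi_0\le\varphi\le\varphi_1$ show that its data are $(K,\Psi,\gamma)$. ∎

*Proof of Theorem 1.4.* Minimizing solutions are stable. Proposition 5.3 and Lemma 5.1 give the other implications and the assertion about three ends. The parametrization follows from Proposition 6.1 and (3.3). ∎

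*Proof of Corollary 1.5.* Here $P(u)=\frac14u^4-u$. Its critical values are $-\frac34\omega^j$, where $\omega=e^{2\pi i/3}$. They span a triangle $K_*$, which is the only possible polygon.

For $|u|>1$ we have $u\cdot\nabla_uW=3(|u|^6-\operatorname{Re}u^3)>0$. The maximum principle, applied to a limit of translates, shows that every bounded solution takes values in the closed unit disk $\overline D$.

The map $P$ is injective on $\overline D$, because $\operatorname{Re}P'<0$ there except at three points. Since $|P|\ge\frac34$ on $\partial D$, Rouché's theorem shows that $P(\overline D)$ contains the closed disk of radius $\frac34$, and hence contains $K_*$. The inverse of $P|_{\overline D}$ therefore makes $K_*$ admissible. It is the only possible choice of $\Psi$, since every admissible polygon comes from a bounded solution.

A translation makes $\gamma=0$, so the junction is unique up to isometries. If $u$ is the solution with $\gamma=0$, then $\bar\omega\,u(\omega z)$ and $\overline{u(\bar z)}$ solve (1.4) with the same data. They equal $u$, which proves equivariance.

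For a nonconstant one-dimensional solution $U$ of (1.4), the curve $P\circ U$ runs along an edge of $K_*$ at speed $g(P\circ U)$. This determines $U$ up to translation and reversal. All three edges occur, as the ends of the junction. ∎

*Remark 6.1.* For $f=u^N-1$, the same argument shows that the admissible polygons are exactly those spanned by three or more of the $N$ critical values. These values form a regular $N$-gon, and their mutual distances are the surface tensions. Thus any $k\ge3$ of the phases meet in a $(k-3)$-parameter family of minimizing junctions. In particular, the exception in Theorem 1.2(b) occurs for every $k\ge3$.

## References

[1] N. D. Alikakos, S. I. Betelú and X. Chen, Explicit stationary solutions in multiple well dynamics and non-uniqueness of interfacial energy densities, *European J. Appl. Math.* 17 (2006).

[2] N. D. Alikakos, G. Fusco and Z. Geng, On the planar four-junction solution to a vector-valued Allen–Cahn system, arXiv:2611.20042.

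[3] N. D. Alikakos and Z. Geng, On the triple junction problem without symmetry hypotheses, *Arch. Ration. Mech. Anal.* 248 (2024).

[4] L. Ambrosio and X. Cabré, Entire solutions of semilinear elliptic equations in $\mathbb R^3$ and a conjecture of De Giorgi, *J. Amer. Math. Soc.* 13 (2000).

[5] F. Bethuel, Asymptotics for two-dimensional vectorial Allen–Cahn systems, arXiv:2003.10189.

[6] L. Bronsard, C. Gui and M. Schatzman, A three-layered minimizer in $\mathbb R^2$ for a variational problem with a symmetric three-well potential, *Comm. Pure Appl. Math.* 49 (1996).

[7] L. Caffarelli, N. Garofalo and F. Segàla, A gradient bound for entire solutions of quasi-linear equations and its consequences, *Comm. Pure Appl. Math.* 47 (1994).

[8] S. M. Carroll, S. Hellerman and M. Trodden, Domain wall junctions are 1/4 BPS states, *Phys. Rev. D* 61 (2000).

[9] H. Chan, X. Fernández-Real, A. Figalli, E. Florit-Simon and J. Serra, Stable solutions of the Allen–Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.

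[10] D. Gaiotto, G. W. Moore and E. Witten, Algebra of the infrared, arXiv:1506.04087.

[11] Z. Geng, Uniqueness of the blow-down limit for a triple junction problem, *Comm. Pure Appl. Math.* 78 (2025).

[12] Z. Geng, Half-space minimizing solutions of a two-dimensional Allen–Cahn system, arXiv:2512.24610.

[13] Z. Geng, Classification of minimizing solutions to a two-dimensional Allen–Cahn system, arXiv:2607.19671.

[14] N. Ghoussoub and C. Gui, On a conjecture of De Giorgi and some related problems, *Math. Ann.* 311 (1998).

[15] G. W. Gibbons and P. K. Townsend, Bogomol'nyi equation for intersecting domain walls, *Phys. Rev. Lett.* 83 (1999).

[16] T. Laux and K. Takasao, Convergence of a vector-valued Allen–Cahn system to Brakke's multiphase mean curvature flow, arXiv:2608.26842.

[17] Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, Stable De Giorgi conjecture of the Allen–Cahn equation in $\mathbb R^3$, arXiv:2609.21680.

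[18] Y. Liu and J. Wei, Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane, *Rev. Mat. Iberoam.* 38 (2022).

[19] C. Mantoulidis, Allen–Cahn min-max on surfaces, *J. Differential Geom.* 117 (2021).

[20] M. J. Micallef, Stable minimal surfaces in Euclidean space, *J. Differential Geom.* 19 (1984).

[21] L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, *Comm. Pure Appl. Math.* 38 (1985).

[22] R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.

[23] P. M. Saffin, Tiling with almost-BPS junctions, arXiv:hep-th/9907066.

[24] É. Sandier and P. Sternberg, Allen–Cahn solutions with triple junction structure at infinity, *Comm. Pure Appl. Math.* 77 (2024).

[25] P. Smyrnelis, Gradient estimates for semilinear elliptic systems and other related results, arXiv:1401.4847.

[26] K. Wang, Some remarks on the structure of finite Morse index solutions to the Allen–Cahn equation in $\mathbb R^2$, *NoDEA* 24 (2017).

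[27] K. Wang and J. Wei, Finite Morse index implies finite ends, *Comm. Pure Appl. Math.* 72 (2019).
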